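\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\providecommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\wt}[1]{\widetilde{#1}}

\title{A Remark On $C^{1,1}$ Solutions of the Special Lagrangian Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a solution of the special Lagrangian equation
\[
\sum_{i=1}^{5}\arctan\lambda_i(D^2u)=0 \quad\text{in } \R^5
\]
which is $C^{1,1}$ but not $C^2$. Its gradient graph is a non-flat special Lagrangian cone. This answers a question stated by Mooney and Savin \cite{MS}.
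\end{abstract}

\maketitle

\section{Introduction}
The purpose of this note is to establish

\begin{thm}\label{SL}
For a symmetric $n\times n$ matrix $M$ with eigenvalues $\lambda_i(M)$, let
\[
F(M)=\sum_{i=1}^n\arctan\lambda_i(M).
\]

i) The equation $F(D^2u)=0$ has a viscosity solution $u$ in $\R^5$ which is homogeneous of degree two, real analytic outside the origin, and of class $C^{1,1}$, but not $C^2$ at the origin.

ii) There is $\varepsilon_0>0$ such that, whenever
\[
n\geq5 \quad\text{and}\quad |\Theta|<(n-5)\frac{\pi}{2}+\varepsilon_0,
\]
the equation $F(D^2u)=\Theta$ has a viscosity solution in $\R^n$ which is homogeneous of degree two and $C^{1,1}$, but not $C^2$.
\end{thm}

In geometric terms, $\{x+iDu(x):x\in\R^5\}\subset\C^5$ is a special Lagrangian cone with an isolated singularity. It is therefore area-minimizing \cite{HL}, and it is a Lipschitz graph over a Lagrangian plane.

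Standard arguments, given in Section \ref{last}, reduce Thm.\ref{SL} to the following statement about a modified equation.

\begin{thm}\label{main}
There exist $\Lambda>0$, a function $\wt F$ on the space $\Sym(5)$ of real symmetric $5\times5$ matrices, and a nonzero odd function $u\in C^2(\R^5\setminus\{0\})$, positively homogeneous of degree two, such that

i) $\wt F$ is uniformly elliptic, and $\wt F(M)=F(M)$ when $\norm{M}\leq\Lambda$;

ii) $\wt F(D^2u)=0$ in $\R^5\setminus\{0\}$;

iii) $\norm{D^2u}\leq\Lambda$ in $\R^5\setminus\{0\}$.
\end{thm}

Viscosity solutions of $F(D^2u)=\Theta$ are known to be smooth if $|\Theta|\geq(n-2)\pi/2$ \cite{WY2}, or if $u$ is convex \cite{CSY}. For smaller phases, singular solutions were found by Nadirashvili and Vl\u{a}du\c{t} \cite{NV1}, D.~Wang and Yuan \cite{WY1}, and Mooney and Savin \cite{MS}. All of them have unbounded Hessian. Whether a $C^{1,1}$ solution can be singular, or equivalently whether a non-flat graphical special Lagrangian cone exists, is listed as open in the introduction of \cite{MS}. There are no such solutions for $n=3$ by Yuan \cite{Y1}, and according to \cite{NV2,MS} five is the least dimension in which they could occur.

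The closest earlier result is due to Nadirashvili, Tkachev and Vl\u{a}du\c{t} \cite{NTV}. They showed that $P(x)/|x|$, with $P$ the Cartan cubic on $\R^5$, solves some uniformly elliptic Hessian equation; see \cite{Chu1,Chu2} for recent generalizations. In these works the function comes first and the operator is built to fit it. We borrow the symmetry of their example, but our operator is prescribed and the function has to be found. The reduction of an equivariant minimal cone to an ordinary differential equation goes back to Hsiang and Lawson \cite{HsL}.

We also use a device of Yu Wang \cite{W}, who credits it to Savin: change the operator outside a set of matrices containing the Hessian of the solution, so that it becomes uniformly elliptic. In \cite{W} the Hessian bound is a hypothesis, and the extension is concave and yields regularity. Here the order is reversed. We first extend $F$, which is not concave. The extended equation can be integrated globally for all initial values, so a shooting argument applies. We then show that the solution it selects never reaches the region where $F$ was changed.

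\bigskip

\section{The Proof of Thm.\ref{main}}
Identify $\R^5$ with the space $V$ of traceless symmetric $3\times3$ matrices, normed by $|X|^2=\tr X^2$. On the plane of diagonal matrices in $V$ we use polar coordinates $(r,\theta)$, in which the diagonal entries are
\[
x_j=\sqrt{2/3}\; r\cos(\theta-2\pi j/3),\qquad j=0,1,2.
\]
Permutations of the entries are generated by $\theta\mapsto-\theta$ and $\theta\mapsto\theta+2\pi/3$.

Let $p$ be an even $C^2$ function of period $2\pi/3$, and put $q=-p'/2$. There is a unique function $u$ on $V$, invariant under orthogonal conjugation, with
\begin{equation}\label{ansatz}
u=\tfrac12r^2p(\theta)\quad\text{on diagonal matrices}.
\end{equation}
A symmetric $C^2$ function of the eigenvalues is a $C^2$ function of the matrix \cite{LS}, so $u\in C^2(V\setminus\{0\})$.

At a diagonal matrix with $0<\theta<\pi/3$, the eigenvalues of $D^2u$ are those of
\[
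B=\begin{pmatrix}p&-q\\-q&p-q'\end{pmatrix},
\]
together with
\begin{equation}\label{mu}
\mu_j=p-d_j,\qquad d_j=q\cot(\theta+j\pi/3),\qquad j=0,1,2.
\end{equation}
Indeed, $B$ is the Hessian of \eqref{ansatz} in the polar frame. The gradient $Du=r(p\,e_r-q\,e_\theta)$ is a diagonal matrix, say with entries $y_j$. Differentiating the identity $Du(OXO^t)=O\,Du(X)\,O^t$ in $O$ shows that the off-diagonal direction $(i,k)$ is an eigenvector with eigenvalue $(y_i-y_k)/(x_i-x_k)$. The three differences $x_i-x_k$ are constant multiples of $r\sin(\theta+j\pi/3)$, which gives \eqref{mu}.

\medskip

The extension of $F$ is as follows.

\begin{defn}\label{ext}
Given $\Lambda>0$, set
\[
a(t)=\int_0^t\frac{ds}{1+\min\{s^2,\Lambda^2\}},\qquad \wt F(M)=\sum_i a(\lambda_i(M))
\]
for symmetric matrices $M$ of any size.
\end{defn}

\begin{rem}
The function $\wt F$ is odd and equals $F$ on $\{\norm M\leq\Lambda\}$. Since eigenvalues are monotone in the matrix,
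\begin{equation}\label{ue}
\frac{\tr N}{1+\Lambda^2}\leq\wt F(M+N)-\wt F(M)\leq\tr N\qquad\text{for } N\geq0.
\end{equation}
Thus i) of Thm.\ref{main} holds for every $\Lambda$.
\end{rem}

For functions of the form \eqref{ansatz}, the equation $\wt F(D^2u)=0$ leads to the problem
\begin{equation}\label{ode}
p'=-2q,\qquad \wt F(B)+\sum_{j=0}^2a(\mu_j)=0,\qquad p(0)=c,\quad q(0)=0.
\end{equation}
We work on $I=[0,\pi/6]$ and look for $c>0$ with $p(\pi/6)=0$.

\begin{lem}\label{ivp}
For every $c\in\R$, problem \eqref{ode} has a unique solution $(p,q)\in C^1(I)$. The solution is a Lipschitz function of $c$ with values in $C^1(I)$, and it vanishes for $c=0$. As $\theta\to0$, the five eigenvalues tend to $c,c,c,\mu,\mu$, where
\[
\mu=c-q'(0),\qquad 3a(c)+2a(\mu)=0.
\]
\end{lem}

\begin{proof}
By \eqref{ue}, the second equation in \eqref{ode} can be solved for $q'$:
\[
q'=H(\theta,p,q,q\cot\theta).
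\]
Here $H(\theta,p,q,k)$ is continuous on $I\times\R^3$, uniformly Lipschitz in $(p,q,k)$, nonincreasing in $k$, and $H(\theta,0,0,0)=0$. Because of the monotonicity in $k$, any two solutions satisfy
\[
|q-\bar q|'\leq C(|p-\bar p|+|q-\bar q|)\quad\text{a.e.}
\]
Gronwall's inequality gives $|p-\bar p|\leq C|c-\bar c|$ and $|q-\bar q|\leq C\theta|c-\bar c|$. The equation then gives $|q'-\bar q'|\leq C|c-\bar c|$. This proves uniqueness and Lipschitz dependence.

The same estimates hold, uniformly in $\epsilon$, for the regular problem with $\cot\theta$ replaced by $\cot(\theta+\epsilon)$. Comparing with the zero solution and letting $\epsilon\to0$, we obtain a Lipschitz solution of \eqref{ode} which is $C^1$ on $(0,\pi/6]$.

The function $k=q/\theta$ is bounded and satisfies
\[
\theta k'=H(0,c,0,k)-k+o(1)\qquad\text{as }\theta\to0.
\]
The function $k\mapsto H(0,c,0,k)-k$ has slope at most $-1$, and hence a unique zero $k_0$. Fix $\eta>0$. If $k(\theta_1)\geq k_0+\eta$ for a sufficiently small $\theta_1$, then $\theta k'\leq-\eta/2$ on $(0,\theta_1]$, contradicting the boundedness of $k$. The case $k(\theta_1)\leq k_0-\eta$ is excluded in the same way. So $k\to k_0$ and $q'\to k_0$, and the last assertion follows.
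\end{proof}

We call a solution with $c>0$ \emph{monotone} if
\[
p\geq0\quad\text{and}\quad q'\geq2p\qquad\text{on } I,
\]
and \emph{strictly monotone} if both inequalities are strict on all of $I$. Write $(p,q)=\rho(\cos\omega,\sin\omega)$ with $\omega(0)=0$. Then
\begin{equation}\label{polar}
\rho\rho'=q(q'-2p),\qquad \omega'=2+\frac{p(q'-2p)}{\rho^2}.
\end{equation}
For a monotone solution, $q>0$ on $(0,\pi/6]$ and $p$ is strictly decreasing. Moreover, $\omega-2\theta$ is nondecreasing and $\omega(\pi/6)\leq\pi/2$. Therefore
\begin{equation}\label{strip}
2\theta\leq\omega\leq2\theta+\frac\pi6\qquad\text{on } I.
\end{equation}

\medskip

Next we record some identities for the \emph{original equation}, by which we mean \eqref{ode} with $a=\arctan$. Put
\[
\tau=q\cot3\theta,\qquad \chi=\arctan p+\sum_j\arctan\mu_j,\qquad W=W_1+iW_2=\prod_j(1+i\mu_j).
\]
The triple angle formula for the cotangent shows that the elementary symmetric functions of $d_0,d_1,d_2$ are $3\tau$, $-3q^2$ and $-\tau q^2$. Hence
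\begin{equation}\label{W}
W_1=1-3p^2+3q^2+6p\tau,\qquad W_2=p(3-p^2+3q^2)-\tau(3-3p^2+q^2).
\end{equation}
The number $(1+ip)W$ has argument $\chi$, and its real part is
\begin{equation}\label{Gamma}
\Gamma=W_1-pW_2=1-6p^2+p^4+3q^2(1-p^2)+p\tau(9-3p^2+q^2).
\end{equation}
With $s=q^2/(1+p^2)$ we have
\[
\det\begin{pmatrix}1+ip&-iq\\-iq&1+i(p-q')\end{pmatrix}=(1+ip)\bigl[(1+s)+i(p-ps-q')\bigr].
\]
Since $F(B)$ is the continuous argument of this determinant which vanishes at $B=0$,
\[
F(B)=\arctan p+\arctan\frac{p-ps-q'}{1+s}.
\]
So the original equation gives $|\chi|<\pi/2$, $\Gamma>0$, and
\begin{equation}\label{eq}
q'-2p=(1+s)(\tan\chi-p)=(1+p^2+q^2)\frac{W_2}{\Gamma}.
\end{equation}

\medskip

The central estimate says that monotone solutions do not see the modification of $F$.

\begin{lem}\label{key}
For each $c_1\in(0,\sqrt3)$ there is $\Lambda_0$, depending only on $c_1$, with the following property. If $\Lambda>\Lambda_0$ and $(p,q)$ is a monotone solution of \eqref{ode} with $0<c\leq c_1$, then
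\[
\norm B\leq\Lambda_0\quad\text{and}\quad|\mu_j|\leq\Lambda_0\qquad\text{on } I.
\]
In particular, $(p,q)$ solves the original equation.
\end{lem}

\begin{proof}
In this proof $C$ and $\delta$ denote positive constants depending only on $c_1$. We will choose
\[
K>\max\bigl\{2,\tan(\tfrac32\arctan c_1)\bigr\},
\]
depending only on $c_1$, and then $\Lambda_0>K$. By Lem.\ref{ivp}, $\arctan\mu=-\frac32\arctan c$. So all eigenvalues are smaller than $\Lambda$ in absolute value near $\theta=0$, and
\[
\chi(0)=\tfrac32\arctan c<\arctan K.
\]
Let $[0,\theta_1]\subset I$ be the largest interval on which all eigenvalues lie in $[-\Lambda,\Lambda]$. There the original equation holds, and $0\leq p\leq c_1$.

We claim that, for $K$ large, $\chi'<0$ at every point of $(0,\theta_1]$ where $\tan\chi=K$. From \eqref{mu} we get $q\mu_j'=d_j^2-q^2-q'd_j$. Also
\[
d_j^2=(p-\mu_j)^2\leq(1+p^2)(1+\mu_j^2)\leq4(1+\mu_j^2).
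\]
Since $p'\leq0$, it follows that
\begin{equation}\label{chiprime}
q\chi'\leq12-q'D,\qquad D=\sum_j\frac{d_j}{1+\mu_j^2}.
\end{equation}
Regard $W$ as a function of $(\theta,p,q)$. Then $D=-q\,\partial_q\arg W$, and \eqref{W} gives
\[
q\,\partial_qW_1=6q^2+6p\tau,\qquad q\,\partial_qW_2=6pq^2-3\tau(1-p^2+q^2).
\]
Expanding $|W|^2D=W_2\,q\,\partial_qW_1-W_1\,q\,\partial_qW_2$, we find
\begin{equation}\label{D}
\begin{split}
|W|^2D&=3\tau(1+p^2-q^2)^2+12pq^2(1+p^2-p\tau+\tau^2)\\
&\geq3\tau(1+p^2-q^2)^2+12pq^2.
\end{split}
\end{equation}

Now suppose $\tan\chi=K$. We bound $p$ from below and $\tau$ from above. On $I$ we have
\[
\mu_0\leq p-\sqrt3q,\qquad \mu_1\leq p,\qquad \mu_2\leq p+\sqrt3q.
\]
For $p\geq0$ and any real $d$,
\begin{equation}\label{pair}
\arctan(p+d)+\arctan(p-d)=\arg\bigl((1+ip)^2+d^2\bigr)\in[0,2\arctan p].
\end{equation}
Thus $\pi/4\leq\chi\leq4\arctan p$, and so $p\geq p_1:=\tan(\pi/16)$. Using $9-3p^2\geq9-3c_1^2>0$ in \eqref{Gamma}, we get
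\[
(\delta\tau-C)(1+q^2)\leq\Gamma=\sqrt{1+p^2}\,|W|\cos\chi\leq\frac CK(1+\tau)(1+q^2).
\]
For $K$ large this forces $\tau\leq C$, and hence $|W|\leq C(1+q^2)$.

By \eqref{strip}, $d_0\geq p\tan2\theta\cot\theta\geq2p_1$. Consequently
\[
9\tau^2+6q^2=\sum_jd_j^2\geq4p_1^2.
\]
So either $q^2\geq p_1^2/2$, or else $\tau\geq p_1/3$ and $1+p^2-q^2\geq1$. In both cases \eqref{D} gives $|W|^2D\geq\delta(1+q^2)$, and therefore $D\geq\delta/(1+q^2)$. On the other hand, \eqref{eq} gives $q'\geq(1+q^2)(K-2)/4$. Inserting these bounds in \eqref{chiprime},
\[
q\chi'\leq12-\delta(K-2)<0
\]
for $K$ large. This proves the claim.

It follows that $\tan\chi\leq K$ on $[0,\theta_1]$. By \eqref{eq},
\[
0\leq q'\leq2+K+Kq^2.
\]
As $p'=-2q$, the function $\log(2+K+Kq^2)+Kp$ is nonincreasing. Therefore
\[
q'\leq K_1:=(2+K)e^{2K},\qquad 0\leq q\leq K_1\theta,\qquad |d_j|\leq K_1.
\]
All eigenvalues are thus bounded by $\Lambda_0:=2+2K_1$ on $[0,\theta_1]$. Since $\Lambda_0<\Lambda$, we must have $\theta_1=\pi/6$.
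\end{proof}

The next lemma involves only the original equation, so it is independent of $\Lambda$.

\begin{lem}\label{large}
There is $c_1\in(0,\sqrt3)$ such that the original equation has no monotone solution with $c=c_1$.
\end{lem}

\begin{proof}
Suppose $(p,q)$ is a monotone solution with $c<\sqrt3$ close to $\sqrt3$. We will contradict \eqref{strip}. Put
\[
S=q^2,\qquad v=3-p^2>0.
\]
Let $[0,\theta_1]$ be the part of $I$ on which $v\leq2/3$. There $p\geq\sqrt{7/3}>3/2$.

We have $\arctan\mu_0>-\pi/2$, $\mu_1\geq p-q/\sqrt3$ and $\mu_2\geq p+q/\sqrt3$. By \eqref{pair},
\[
\chi\geq\arg\bigl[(1+ip)\bigl(3(1+ip)^2+S\bigr)\bigr]-\frac\pi2,
\]
where the argument lies in $(0,\pi)$. In other words,
\[
\tan\chi\geq\frac{9p^2-3-S}{p\,(9-3p^2+S)}.
\]
Substituting in \eqref{eq}, we obtain
\[
q'\geq2p+\frac{(1+p^2+S)(3p^2-3-S)}{p\,(9-3p^2+S)}=\frac{24+8S-S^2-4Sv-3v^2}{p\,(3v+S)}.
\]
Both $S'=2qq'$ and $v'=4pq$ are positive on $(0,\theta_1]$. So we may regard $v$ as a function of $S$, and as long as $S\leq2$,
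\[
\frac{dv}{dS}=\frac{2p}{q'}\leq h(S,v):=\frac{2(3-v)(3v+S)}{24+8S-S^2-4Sv-3v^2}.
\]
The denominator of $h$ is positive on the rectangle $[0,2]\times[0,2/3]$, so $h$ has a Lipschitz constant $L$ there. Clearing denominators, the inequality $h(S,S^2/6)\leq S/3$ becomes
\[
S\Bigl(6-S-\frac{S^3}6-\frac{S^4}{12}\Bigr)\geq0,
\]
which holds on $[0,2]$. Hence
\[
\frac{d}{dS}\Bigl(v-\frac{S^2}{6}\Bigr)\leq L\Bigl|v-\frac{S^2}{6}\Bigr|,
\]
and Gronwall's inequality gives $v\leq S^2/6+\epsilon$, where $\epsilon=(3-c^2)e^{2L}$. This bound is trivial when $S\geq2$. Thus
\begin{equation}\label{quartic}
q^4\geq6(v-\epsilon)\qquad\text{on }[0,\theta_1].
\end{equation}

We now estimate $\theta_1$. From $q'\geq2p\geq3$ we get $v'\geq18\theta$, so the interval on which $v\leq\epsilon$ has length at most $\sqrt\epsilon/3$. On the remaining interval we use $v'=4pq$ and \eqref{quartic}. With $x=\sqrt{6/7}$, this gives
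\[
\theta_1\leq\frac{\sqrt\epsilon}3+\int_0^{2/3}\frac{dv}{4\sqrt{7/3}\,(6v)^{1/4}}=\frac{\sqrt\epsilon}3+\frac x9.
\]
In particular, $\theta_1<\pi/6$ for small $\epsilon$, and so $v(\theta_1)=2/3$. At that point $p^2=7/3$ and $q^4\geq4-6\epsilon$. Therefore
\[
\omega(\theta_1)-2\theta_1\geq\arctan x-\frac{2x}9-o(1)\qquad\text{as } c\to\sqrt3.
\]
Since $0.925<x<0.926$,
\[
\arctan x-\frac{2x}9\geq\frac\pi4-\frac{1-x}{1+x}-\frac{2x}9>\frac\pi4-0.04-0.21>\frac\pi6.
\]
This contradicts \eqref{strip} once $c$ is close enough to $\sqrt3$.
\end{proof}

Fix $c_1$ as in Lem.\ref{large}, and then fix $\Lambda>\Lambda_0$ as in Lem.\ref{key}.

\begin{lem}\label{strict}
i) For all small $c>0$, the solution of \eqref{ode} is strictly monotone.

ii) If the solution with $0<c\leq c_1$ is monotone and $p(\pi/6)>0$, then it is strictly monotone.
\end{lem}

\begin{proof}
In both cases the original equation holds on $I$. In case i) this is because Lem.\ref{ivp} bounds all eigenvalues by $Cc$, and in case ii) it follows from Lem.\ref{key}. At $\theta=0$ we have
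\[
q'-2p=\tan(\tfrac32\arctan c)-c>0.
\]
By \eqref{W},
\[
W_2\sin3\theta=\rho Y,\qquad Y:=3\sin(3\theta-\omega)+\rho^2\sin3(\omega-\theta).
\]
So by \eqref{eq}, $q'-2p$ and $Y$ have the same sign on $(0,\pi/6]$. At a zero of $Y$, \eqref{polar} gives $\rho'=0$ and $\omega'=2$, and hence
\begin{equation}\label{Yprime}
Y'=3\cos(3\theta-\omega)+3\rho^2\cos3(\omega-\theta).
\end{equation}

i) For small $c$ we have $\rho^2\leq1/2$. Suppose there is a first point $\theta_1\in(0,\pi/6]$ at which $p$ or $q'-2p$ vanishes. If $p(\theta_1)=0$, then $W_2=-\tau(3+q^2)\leq0$ there. So in either case $Y(\theta_1)=0$ and $Y'(\theta_1)\leq0$. At this point $|3\theta-\omega|\leq\pi/2$ and $|\sin(3\theta-\omega)|\leq1/6$. Thus $\cos(3\theta-\omega)>1/2$, and \eqref{Yprime} gives $Y'(\theta_1)>0$, a contradiction.

ii) We have $p>0$ on $I$. At $\theta=\pi/6$ we have $\tau=0$, so $W_2=p(3-p^2+3q^2)>0$. It remains to exclude a zero $\theta\in(0,\pi/6)$ of $Y$. Since $Y\geq0$, such a zero would satisfy $Y=Y'=0$. Put
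\[
\xi=\omega-3\theta,\qquad \eta=3(\omega-\theta)=3\xi+6\theta.
\]
By \eqref{strip}, $0<\eta<\pi$ and $-\theta\leq\xi\leq\pi/6-\theta$. The equations $Y=Y'=0$ read
\[
3\sin\xi=\rho^2\sin\eta,\qquad \cos\xi=-\rho^2\cos\eta.
\]
They imply $0<\xi<\pi/6$, $\eta>\pi/2$, and
\[
\tan(\pi-\eta)=3\tan\xi<\tan3\xi.
\]
Hence $\pi<\eta+3\xi=6(\xi+\theta)\leq\pi$, which is absurd.
\end{proof}

We can now finish the proof of Thm.\ref{main}. Let $c_*$ be the supremum of those $c\in(0,c_1]$ such that the solution of \eqref{ode} is strictly monotone for every initial value in $(0,c)$. By Lem.\ref{strict}~i), $c_*>0$. By Lem.\ref{ivp}, the solution $(p,q)$ with $c=c_*$ is monotone. By Lem.\ref{key} it solves the original equation, so Lem.\ref{large} gives $c_*<c_1$.

Strict monotonicity is an open condition on $c$, again by Lem.\ref{ivp}. Hence $(p,q)$ is not strictly monotone, and Lem.\ref{strict}~ii) gives
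\[
p(\pi/6)=0.
\]
Then $W_2(\pi/6)=0$, and \eqref{eq} gives $p''(\pi/6)=0$. Also $p'(0)=0$. So $p$ extends to a $C^2$ function on $\R$ which is even about $0$ and odd about $\pi/6$. The extension satisfies $p(\theta+\pi/3)=-p(\theta)$.

The function $u$ given by \eqref{ansatz} is therefore odd and of class $C^2(V\setminus\{0\})$. It is not zero, because $p(0)=c_*>0$. Every $X\in V$ with distinct eigenvalues is conjugate, up to sign, to a diagonal matrix with $0<\theta\leq\pi/6$. At such points ii) follows from \eqref{ode} and the oddness of $u$ and $\wt F$, and iii) follows from Lem.\ref{key}. By continuity both hold on $V\setminus\{0\}$. This proves Thm.\ref{main}.

\bigskip

\section{The Proof of Thm.\ref{SL}}\label{last}
Let $u$ be the function from Thm.\ref{main}, with $u(0)=0$. By i)--iii), $F(D^2u)=0$ outside the origin. A $C^2$ solution of an analytic elliptic equation is analytic (Lem.17.16 in \cite{GT}, and \cite{Mo}), so $u$ is analytic there. By iii) and homogeneity, $u\in C^{1,1}$. A $C^{1,1}$ function which solves a continuous elliptic equation almost everywhere is a viscosity solution \cite{L}. Finally, a function which is homogeneous of degree two and $C^2$ at the origin is a quadratic form, and hence even. Since $u$ is odd and nonzero, it is not $C^2$ at the origin. This proves i).

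For ii) we rotate the gradient graph, as in \cite{Y2}. Let $|\beta|<\beta_0:=\arctan(1/\Lambda)$. The map
\[
x\mapsto\cos\beta\;x-\sin\beta\;Du(x)
\]
is a bi-Lipschitz bijection of $\R^5$. So the Lagrangian cone $e^{i\beta}\{x+iDu(x)\}$ is the gradient graph of a $C^{1,1}$ function $u_\beta$, homogeneous of degree two. The cone is not a plane, so $u_\beta$ is not $C^2$. The rotation adds $\beta$ to each $\arctan\lambda_i$, and so $F(D^2u_\beta)=5\beta$. For $n\geq5$ and $|\gamma|<\pi/2$, the function
\[
u_\beta(x_1,\dots,x_5)+\frac{\tan\gamma}2\sum_{i>5}x_i^2
\]
solves the equation with $\Theta=5\beta+(n-5)\gamma$ almost everywhere, and thus in the viscosity sense. This proves ii) with $\varepsilon_0=5\beta_0$.

\begin{rem}
By the comparison principle, the Dirichlet problem for $F(D^2w)=0$ in the unit ball of $\R^5$, with the real analytic boundary values $u|_{\partial B_1}$, has no classical solution.
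\end{rem}

\begin{rem}
If $u$ is as in Thm.\ref{SL}, then $w(z)=4u(\re z)$ solves the deformed Hermitian--Yang--Mills equation
\[
\sum_i\arctan\lambda_i(w_{j\bar k})=\Theta\quad\text{in }\C^n.
\]
It has bounded Hessian and is not $C^2$. So the theorem of \cite{W}, that a Laplacian bound gives $C^{2,\alpha}$ regularity for the complex Monge--Amp\`ere equation, has no analogue for this equation at these phases.
\end{rem}

\begin{rem}
Our argument does not cover the remaining subcritical phases, those with $(n-5)\pi/2+\varepsilon_0\leq|\Theta|<(n-2)\pi/2$. Nor does it decide whether there is a smooth non-quadratic entire solution with bounded Hessian.
\end{rem}

\end{document}
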